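# Torsion in Heegaard Floer homology, and contact invariants that depend on the characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct hyperbolic integer homology spheres whose Heegaard Floer homology contains torsion generated by contact invariants. We determine which sets of characteristics can be the non-vanishing locus of a contact invariant. We also show that every finite abelian group is a direct summand of the knot Floer homology of a knot in $S^3$.

## 1. Introduction

Heegaard Floer homology is defined over $\mathbb Z$. It is a long-standing question whether $\widehat{HFK}(K)$ for a knot $K\subset S^3$, or $\widehat{HF}(Y)$ and $HF^+(Y)$ for a rational homology sphere $Y$, can contain torsion (for knots, see [OSS, Chapter 17]). The best previous result I know is due to Jabuka and Mark [JM]. They found torsion in $HF^+$ and $HF^\infty$ of $\Sigma_g\times S^1$ for $g\geq3$, where $b_1\geq7$.

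There is a parallel question for the contact invariants $c(\xi)\in\widehat{HF}(-Y)$ and $c^+(\xi)\in HF^+(-Y)$. Twisted coefficients can detect contact structures that untwisted coefficients miss [Gh], and many tight structures have vanishing invariant over $\mathbb Z$ [GHV, Ma]. To my knowledge, no example was known in which the vanishing of the untwisted invariant depends on the coefficient field.

We answer both questions.

**Theorem A.** *Let $P$ be a finite set of primes. Let $\mathcal S$ be either $P$ or its complement in $\{0\}\cup\{\text{primes}\}$. For every $k\geq1$ there is a hyperbolic integer homology sphere $Y$ with $2^k$ contact structures, all homotopic as plane fields, such that:*

1. *Over a field of characteristic in $\mathcal S$, their invariants $c$ are linearly independent, and so are their invariants $c^+$.*
2. *Over any other field, all these invariants vanish.*
3. *If $\mathcal S=\{p\}$, the integral invariants generate a direct summand $(\mathbb Z/p)^{2^k}$ of $\widehat{HF}(-Y)$, and of $HF^+(-Y)$.*

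No other sets $\mathcal S$ can occur for $c(\xi)$, because $\widehat{HF}$ is finitely generated. In particular, some contact structures have an invariant that vanishes over $\mathbb F_2$ but not over $\mathbb Q$, and others have the opposite behaviour.

**Theorem B.** *For every finite abelian group $G$ there is a knot $K\subset S^3$ such that $G$ is a direct summand of $\widehat{HFK}(K,g(K))$ and of $HF^+(S^3_1(K))$, and a subgroup of $\widehat{HF}(S^3_1(K))$.*

**Method.** Wu [Wu], extending an argument of Plamenevskaya [Pl], distinguishes Legendrian surgeries on different stabilizations of a link. The maps of the common cobordism, in its different $\mathrm{Spin}^c$ structures, act as a dual basis to the contact classes. His argument needs no filling, only $c^+\neq0$ for the initial manifold. It therefore applies one characteristic at a time, even to torsion classes. Section 6 uses it twice: to pass from $c$ to $c^+$, and to produce the homology spheres of Theorem A.

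The initial class comes from two new constructions. Section 3 builds sutured Heegaard diagrams that compute the cohomology of an arbitrary flag complex, with a prescribed contact class. Section 5 closes them up without losing that class. As in Wu's treatment of weak fillings, it weights holomorphic discs by a formal variable. Theorem B follows from Sections 3 and 4 alone.

## 2. Background

Coefficients are in $\mathbb Z$ unless stated otherwise, and contact classes are defined up to sign. An element $x$ of an abelian group $H$ *survives* in a field $\mathbb F$ if $x\otimes1\neq0$ in $H\otimes\mathbb F$. By universal coefficients, a contact class survives in $\mathbb F$ exactly when the invariant with $\mathbb F$ coefficients is nonzero. If a homomorphic image of $x$ survives, so does $x$.

All sutured manifolds are balanced. For a Seifert surface $R$, let $S^3(R)$ denote its sutured complement. A decomposing surface is *good* if it has no closed components and each of its boundary components crosses the sutures. We use the following results.

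**(F1)** [J2, Theorems 1.3, 1.5, 8.2, Lemma 4.5]. Suppose $(M,\gamma)$ is decomposed into $(M',\gamma')$ along a good surface, or along a surface without closed components whose boundary lies in the sutures. Then $SFH(M',\gamma')$ is the summand of $SFH(M,\gamma)$ in the outer $\mathrm{Spin}^c$ structures. A surface of the second kind can be isotoped to a good one without changing $(M',\gamma')$. A taut sutured manifold is reduced to a product by good decompositions. Finally, $SFH(S^3(R))\cong\widehat{HFK}(\partial R,g(R))$.

**(F2)** [HKM1, Section 6], [HKM2, Theorems 1.1, 1.3]. A contact manifold with convex boundary and dividing set $\gamma$ has a class $EH\in SFH(-M,-\gamma)$. For the complement of a Darboux ball in a closed manifold, this class is $c$.

- **(a)** Let $M'\subset\operatorname{int}M$ be a contact submanifold with convex boundary, such that every component of $M\setminus M'$ meets $\partial M$. Then some homomorphism sends $EH(M')$ to $EH(M)$.
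- **(b)** Given a good decomposition of $M$ into $M'$, any contact structure on $M'$ glues to one on $M$, in which the surface is convex with boundary-parallel dividing set. For such a convex surface, a split injection sends $EH(M')$ to $EH(M)$.

The tight structure on a product sutured manifold has $EH$ a generator of $\mathbb Z$.

**(F3)** [OS4], [Gh, Lemma 2.11], [Wu, Proposition 3.3]. Let $(Y',\xi')$ be Legendrian surgery on a link in $(Y,\xi)$, with cobordism $W$ and canonical $\mathrm{Spin}^c$ structure $\mathfrak t$. Then $F^+_{W,\mathfrak s}(c^+(\xi'))$ equals $c^+(\xi)$ if $\mathfrak s=\mathfrak t$, and is zero otherwise. The class $c_1(\mathfrak t)$ evaluates on a capped Seifert surface as the rotation number [Go, Wu].

**(F4)** [LOSS, SV]. Let $L^*$ be an oriented Legendrian knot in $(Y,\xi)$. An open book with $L^*$ on a page gives a doubly pointed diagram for $(-Y,L^*)$, with basepoints $z,w$, which is weakly admissible with respect to $z$. It has a generator $\mathbf x$ representing $c(\xi)$, and no nonconstant disc with $n_z=0$ leaves $\mathbf x$. When $w$ is also blocked, $\mathbf x$ represents $EH$ of the complement of $L^*$ with a basic slice attached to make the sutures meridional. The two orientations of $L^*$ give the two such basic slices.

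This last identification does not depend on coefficients. Puncturing the diagram at $z$ and $w$ gives a partial open book diagram for the complement with a bypass attached.

## 3. Diagrams made of polygons

Let $Q$ be a finite directed graph without directed cycles, with multiple arrows allowed. Suppose its vertices have signs $\epsilon(v)=\pm1$, and every arrow joins vertices of opposite signs. Assume also:

$(*)$ Every negative vertex has in-degree at least $\max(1,\text{out-degree})$.

A *state* is a set $I$ of vertices such that $v\in I$ and $u\to v$ imply $u\in I$. Write $I\searrow J$ if the state $J$ is obtained from $I$ by deleting one positive vertex or adding one negative vertex.

**Proposition 1.** *There is a contact handlebody $(M,\gamma,\eta)$ of positive genus, with convex boundary and connected dividing set, with the following property. A complex computing $SFH(-M,-\gamma)$ has a direct summand $C(Q)$, free on generators $\mathbf x_I$ indexed by the states, in which*
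$$\partial\mathbf x_I=\sum_{I\searrow J}\pm\mathbf x_J,\qquad EH(\eta)=\pm[\mathbf x_\emptyset].$$

*Proof.* **The diagram.** For each vertex $v$, let $k_v$ be the maximum of $1$, its in-degree and its out-degree. Take an oriented $2k_v$-gon $P_v$, and call its corners alternately *entries* and *exits*. Label its sides alternately $\alpha$ and $\beta$. Choose the labelling so that, as a Floer domain, $P_v$ goes from its exits to its entries if $v$ is positive, and from its entries to its exits if $v$ is negative. Thicken $P_v$ slightly, and prolong each side past both of its ends.

For each arrow $u\to v$, choose an exit of $P_u$ and an entry of $P_v$, using no corner twice. Identify neighbourhoods of the two corners, matching $\alpha$ with $\alpha$ and $\beta$ with $\beta$, so that $P_u$ and $P_v$ occupy opposite quadrants. Since $\epsilon(u)=-\epsilon(v)$, the two corners are both initial or both terminal corners of their domains. The identification therefore respects orientations. Call the resulting surface $\Sigma_0$, and call the unused corners *free*.

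Every side joins an entry to an exit. So the $\alpha$-sides concatenate along directed paths of $Q$ into disjoint proper arcs, each running from a free entry to a free exit. The same holds for the $\beta$-sides. Close each arc into a circle using its own oriented band. Then attach further bands, disjoint from the curves, so that the resulting surface $\Sigma$ is connected and has connected boundary.

There is one $\alpha$-circle and one $\beta$-circle for each free entry, and each circle runs once over a band used by no other circle. Hence the diagram is balanced. Each three-dimensional 2-handle cancels its band, so the sutured manifold is a handlebody. Two more bands ensure that its genus is positive. Denote it by $(-M,-\gamma)$. The polygons $P_v$ are the only regions disjoint from $\partial\Sigma$.

**Generators.** Let $\mathbf x_\emptyset$ consist of the free entries. For an integer-valued function $m$ on the vertices, consider the 0-chain
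$$\mathbf x(m)=\mathbf x_\emptyset+\sum_v m_v\,(\text{exits of }P_v-\text{entries of }P_v).$$
Every generator joined to $\mathbf x_\emptyset$ by a domain has this form. Along an $\alpha$- or $\beta$-arc following a path $v_1\to\dots\to v_l$, the multiplicities of $\mathbf x(m)$ at successive corners are
$$1-m_{v_1},\quad m_{v_1}-m_{v_2},\quad\dots,\quad m_{v_{l-1}}-m_{v_l},\quad m_{v_l}.$$
These integers sum to $1$. So $\mathbf x(m)$ is a generator exactly when they are nonnegative along every arc, that is, when $m$ is the indicator function $1_I$ of a state. Put $\mathbf x_I=\mathbf x(1_I)$. These generators span a direct summand of the complex.

The same formula shows that $\mathbf x(m)$ determines $m$. Thus there are no nonzero periodic domains, and the diagram is admissible.

**The differential.** The unique domain from $\mathbf x_I$ to $\mathbf x_J$ is
$$\sum_v\epsilon(v)\,\bigl(1_I(v)-1_J(v)\bigr)\,P_v.$$
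An empty embedded polygon with convex corners has Maslov index one and contributes $\pm1$ [Ra, Lemma 9.11]. Every state is reached from $\emptyset$ through states by adding one vertex at a time. By additivity, the index of the displayed domain is therefore the sum of its coefficients. So it is nonnegative and of index one exactly when $I\searrow J$.

**The contact structure.** By $(*)$, every free entry belongs to a positive polygon. Thus, at each coordinate of $\mathbf x_\emptyset$, both quadrants in which a domain could start lie in regions meeting $\partial\Sigma$. Choose a short proper arc through each coordinate, running through these two quadrants. Its neighbourhood is a 1-handle along which one $\alpha$-curve and one $\beta$-curve run, crossing once.

Remove these handles and call the remaining surface $-S$. The curves become arcs $a_i$ and $b_i'$ in $S$ with adjacent endpoints. Let $b_i$ be the usual small translate of $a_i$. Embed a neighbourhood of $\bigcup a_i$ in $S$ by a map that is the identity along $\partial S$ and takes $b_i$ to $b_i'$. This is a partial open book. Its diagram, as defined in [HKM1, Section 2], is our diagram, and its distinguished generator is $\mathbf x_\emptyset$. Let $\eta$ be the contact structure it supports. ∎

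A simplicial complex is *flag* if every set of pairwise adjacent vertices spans a simplex. Every barycentric subdivision is flag.

**Proposition 2.** *Let $\Delta$ be a finite flag complex and $\sigma$ a maximal simplex. There is a contact handlebody as in Proposition 1 such that $\widetilde H^*(\Delta;\mathbb Z)$ is a direct summand of $SFH(-M,-\gamma)$, and $EH(\eta)$ is the class of the dual cochain $\pm\sigma^*$.*

*Proof.* Give $Q$ three kinds of vertices:

- a positive vertex $a$ for each vertex of $\sigma$;
- a negative vertex $b$ for each vertex of $\Delta$ outside $\sigma$;
- a positive vertex $e_{bb'}$ for each non-adjacent pair $b,b'$ outside $\sigma$.

Draw an arrow $a\to b$ whenever $a$ and $b$ are non-adjacent in $\Delta$. Draw arrows from $b$ and $b'$ to $e_{bb'}$. Since $\Delta$ is flag and $\sigma$ is maximal, every $b$ has an incoming arrow. Repeat incoming arrows until $(*)$ holds.

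Write a state as $(A,B,E)$, according to the three kinds. The differential never decreases $B$. So the states in which $B$ contains a non-adjacent pair span a subcomplex. Filter this subcomplex by $|A|-|B|$. The associated graded complex is a direct sum over pairs $(A,B)$. In each summand, $E$ ranges over all subsets of a nonempty set, and the differential deletes elements of $E$. Deleting one fixed element is an isomorphism between the two halves of the summand, so the summand is acyclic. Hence the subcomplex is acyclic.

The remaining states have $E=\emptyset$. They correspond bijectively to the simplices of $\Delta$, including the empty one, by
$$(A,B,\emptyset)\longmapsto(\sigma\setminus A)\cup B.$$
The empty state corresponds to $\sigma$. The quotient differential adds one vertex to a simplex in all possible ways, with coefficients $\pm1$.

These signs can be made standard. Dualize, and rescale the generators by induction on dimension. The boundary of a simplex $\rho$ is then a cycle in the standard augmented chain complex of $\partial\rho$, with all coefficients $\pm1$. It is therefore the standard boundary up to one sign, which we absorb into $\rho$. So the quotient is the augmented cochain complex of $\Delta$. ∎

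**Corollary 3.** *For each set $\mathcal S$ in Theorem A, there is such a handlebody whose class $EH(\eta)$ survives exactly in the fields of characteristic in $\mathcal S$. If $\mathcal S=\{p\}$, this class has order $p$.*

*Proof.* Let $n=\prod_{p\in P}p$. If $\mathcal S=P$, take a flag triangulation of $S^1\cup_nD^2$, and let $\sigma$ be a triangle. Then $[\sigma^*]$ generates $H^2=\mathbb Z/n$.

Otherwise, attach discs $D_1,D_2$ to $S^1$ with degrees $1$ and $n$, and take $\sigma$ in $D_1$. Then $H^2=\langle D_1^*,D_2^*\rangle/(D_1^*+nD_2^*)\cong\mathbb Z$, and $[\sigma^*]$ is $n$ times a generator. ∎

## 4. Knots in the three-sphere

Let $(M,\gamma)$ be a sutured handlebody of genus $h>0$ with connected suture. Let $\overline T$ be the left-handed trefoil.

**Lemma 4.** *There is a knot $K_1=J\#\overline T$ with a Seifert surface $R_1$ of genus at least two, such that good decompositions take $S^3(R_1)$ to the disjoint union of $(M,\gamma)$ and a product.*

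*Proof.* Choose a symplectic basis $m_i,l_i$ of $H_1(\partial M)$ in which the $m_i$ are meridians. Let $(b_{ij})$ be any symmetric integer matrix. By twisting and linking the handles, we can embed $M$ in $S^3$ with exterior $N$ so that the kernel of the surjection $H_1(\partial M)\to H_1(N)$ is spanned by the classes $l_i-\sum_jb_{ij}m_j$.

Over $\mathbb R$, the space $H_1(\partial M)=H_1(R_+)\oplus H_1(R_-)$ is an orthogonal sum of two symplectic spaces of dimension $h$. The graph of an anti-symplectic isomorphism between them is a Lagrangian transverse to both. Transversality is an open condition, and Lagrangians given by real symmetric matrices $(b_{ij})$ are dense. So transversality to both summands is the non-vanishing of a nonzero polynomial in the $b_{ij}$. It therefore holds for some integer matrix. Fix the corresponding embedding.

The groups $H_1(N,R_\pm)$ are now finite. The Euler characteristic of $SFH(N,\gamma)$ is the determinant of a presentation matrix for one of them, so it is nonzero. Since $N$ is irreducible, $(N,\gamma)$ is taut [J1, Proposition 9.18].

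Let $J$ be the knot $\gamma$, with Seifert surface $R_+$. Decomposing $S^3(R_+)$ along $R_-$ gives $M\sqcup N$, and by (F1) we can reduce $N$ to a product. Let $R_1$ be the boundary sum of $R_+$ with the fibre surface of $\overline T$. A product disc splits $S^3(R_1)$ into $S^3(R_+)$ and a product. ∎

**Lemma 5.** *Let $K=J\#\overline T$ have genus $g\geq2$, and put $H_K=\widehat{HFK}(K,g)$.*

1. *With $U$ acting as zero, $H_K$ is a $\mathbb Z[U]$-module summand of $HF^+(S^3_1(K))$.*
2. *Let $\mathfrak s$ be a $\mathrm{Spin}^c$ structure on $S^3_0(K)$ whose Chern class evaluates to $\pm(2g-2)$ on a generator of $H_2$. For every field $\mathbb F$,*
$$\dim\widehat{HF}(S^3_0(K),\mathfrak s;\mathbb F)=2\dim\widehat{HFK}(K,g;\mathbb F).$$

*Proof.* We use the surgery formula of [OS5]; compare [OS3, Corollary 4.5]. Put $C=CFK^\infty(K)$, $A_s=C\{\max(i,j-s)\geq0\}$ and $B=C\{i\geq0\}$. Let $v,h:A_s\to B$ be the usual maps, and let $\mathcal T^+=H_*(B)$. Each $v_*$ is onto.

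The kernel of $v:A_{g-1}\to B$ is $C\{i<0,\ j\geq g-1\}$. Its homology is $H_K$, with $U=0$, because $\widehat{HFK}$ vanishes above Alexander grading $g$.

The degree-zero generator $\theta$ of $HF^\infty(S^3)$ has a representative in $\{i\leq0,\ j\leq g(J)\}$ for $J$. It has one in $\{i\leq0,\ j\leq0\}$ for $\overline T$. By the Künneth formula it has one in $C\{i\leq0,\ j\leq g-1\}$. So $U\theta$ maps to zero in $H_*(A_{g-1})$, and the map $HF^\infty(S^3)\to H_*(A_{g-1})$ descends to a $U$-equivariant section of $v_*$. Thus
$$H_*(A_{g-1})=\mathcal T^+\oplus H_K,$$
and $v_*$ is the first projection. The same argument works over any field.

For (1), the truncated mapping cone has terms $A_s$ for $|s|\leq g-1$ and $B_s$ for $2-g\leq s\leq g-1$. Its map is onto in homology, so $HF^+(S^3_1(K))$ is the kernel of the induced map. The only map leaving $A_{g-1}$ is $v$. Hence $H_K$ lies in this kernel. It is a summand of the domain, so it is a summand of the kernel.

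For (2), $HF^+(S^3_0(K),\mathfrak s)$ is the homology of the cone of $v\pm h:A_{g-1}\to B$. On $\mathcal T^+$ the induced map is $1\pm U^{g-1}$, an automorphism. So the induced map is onto, and its kernel projects isomorphically and $U$-equivariantly to $\widehat{HFK}(K,g;\mathbb F)$. As $U$ acts by zero, $\widehat{HF}$ has twice this dimension. ∎

**Proof of Theorem B.** Choose a flag complex $\Delta$ with $H^2(\Delta)=G$, for example a triangulated wedge of Moore spaces. We may assume $G\neq0$. By Proposition 2, $G$ is a summand of $SFH(-M,-\gamma)$. It is also a summand of $SFH(M,\gamma)$, since dual complexes have isomorphic torsion.

By Lemma 4 and (F1), $G$ is a summand of $\widehat{HFK}(K_1,g(R_1))$. In particular $g(R_1)=g(K_1)$. By Lemma 5(1), $G$ is a summand of $HF^+(S^3_1(K_1))$ and embeds in the cokernel of $U$. This cokernel embeds in $\widehat{HF}(S^3_1(K_1))$. ∎

## 5. Closing up a contact handlebody

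**Lemma 6.** *Let $C$ be a finitely generated free graded complex over $\mathbb F[t]$, where $\deg t\neq0$. Suppose that $\dim H_*(C|_{t=0})\leq\dim H_*(C|_{t=1})$. Then a homogeneous cycle that is nonzero in $H_*(C|_{t=0})$ is nonzero in $H_*(C|_{t=\pm1})$.*

*Proof.* By graded Smith normal form, $C$ is a direct sum of $a$ copies of $\mathbb F[t]$ and some complexes $\mathbb F[t]\xrightarrow{t^j}\mathbb F[t]$. Suppose $b$ of the latter have $j>0$. The two dimensions are $a+2b$ and $a$, so $b=0$. The cycle therefore has a nonzero coordinate in one of the $a$ copies. By homogeneity this coordinate is a monomial, so it is nonzero at $t=\pm1$. ∎

**Proposition 7.** *A contact handlebody $(M,\gamma,\eta)$ as in Proposition 1 embeds in a closed contact manifold $(Y_0,\xi_0)$ such that $c(\xi_0)$ survives in every field in which $EH(\eta)$ survives. Moreover, $(Y_0,\xi_0)$ is Legendrian surgery on a knot with $tb=1$ in some contact structure on $S^3$. In particular $H_1(Y_0)=\mathbb Z$.*

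*Proof.* The construction does not depend on the field. Throughout, "survives" refers to a field $\mathbb F$ in which $EH(\eta)$ survives.

**Step 1: a Legendrian knot.** By Lemma 4 and (F2b), $S^3(R_1)$ has a contact structure that contains $(M,\eta)$ and whose class survives. Glue in the tight product handlebody $V=R_1\times[-1,1]$ to obtain a contact structure on $S^3$. Then $V$ is a standard neighbourhood of a Legendrian graph with ribbon $R_1$, and $K_1=\partial R_1$ is a transverse knot. Choose a Legendrian approximation $L_1\subset V$ of $K_1$, and an integer $m\geq1$ with $tb(L_1)+2m\geq1$.

In a Darboux ball in $V\setminus R_1$, place the standard ribbon fibre surface of the torus knot $T_{2,2m+1}$. Its boundary has a Legendrian approximation with $tb=2m-1$. The boundary sum $R$ of the two surfaces is the ribbon of a Legendrian graph $\Theta$. The complement of a standard neighbourhood of $\Theta$ is the boundary sum of $S^3(R_1)$ and a tight product. By (F2b), its class survives.

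Put $K=\partial R=K_1\#T_{2,2m+1}$ and $g=g(R)$. Since $SFH(S^3(R))\neq0$, we have $g=g(K)$. The connected sum of the two Legendrian approximations has $tb=tb(L_1)+2m$. After negative stabilizations, we obtain a Legendrian approximation $L\subset V$ of $K$ with $tb(L)=1$. Since $sl(K)=2g-1$, we have $rot(L)=2-2g$.

Let $(Y_0,\xi_0)$ be Legendrian surgery on $L$. It contains $(M,\eta)$, and $Y_0=S^3_0(K)$. The class $c_1(\xi_0)$ evaluates to $\pm(2g-2)$ on a generator of $H_2(Y_0)$.

**Step 2: the complement of the negative stabilization $S_-L$ has a surviving class.** Legendrian approximations are unique up to negative stabilization [EH]. So, for large $q$, a thin tube around $K$ is a standard neighbourhood of a knot Legendrian isotopic to $S_-^qL$.

The characteristic foliation of the ribbon $R$ has only positive singularities and exits along the boundary. After a perturbation near the tube, $R$ therefore meets the complement of the tube in a convex surface with boundary-parallel dividing set. This is the observation used for pages of open books in [EV].

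Cutting along this surface gives a manifold disjoint from $\Theta$. It lies in the complement of a small standard neighbourhood of $\Theta$, so its class survives by (F2a). By (F2b), the class of the complement of $S_-^qL$ survives. That complement contains the complement of $S_-L$, so (F2a) proves the claim.

**Step 3: an upper bound.** Let $r=\dim\widehat{HFK}(K,g;\mathbb F)$. The complement $X$ of $S_-L$ has two longitudinal sutures. Its contact class lies in the relative $\mathrm{Spin}^c$ structure of its contact structure. Trivialize the contact planes on $\partial X$ by the longitudinal direction. The relative Chern class then evaluates on $R$ to
$$\pm rot(S_-L)=\pm\chi(R).$$
By the Chern class criterion of [J2, Section 3], this $\mathrm{Spin}^c$ structure is outer for one orientation of $R$.

Decomposing $X$ along $R$ gives $S^3(R)$ with three parallel sutures. Adding two parallel sutures tensors $SFH$ with $\mathbb Z^2$ [J3, Proposition 9.2]. So, over $\mathbb F$, the $\mathrm{Spin}^c$ summand containing $EH(X)$ has dimension at most $2r$. Reversing orientations does not change these dimensions.

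**Step 4: removing a basepoint.** Let $L^*\subset Y_0$ be the Legendrian core of the surgery torus. It has the same complement as $L$, with dividing slope $1$, and its meridian has slope $0$. Attaching the two basic slices from slope $1$ to slope $0$ gives the complements of $S_+L$ and $S_-L$. Orient $L^*$ so that (F4) gives the latter, and take the corresponding diagram and generator $\mathbf x$.

Let $C$ be the free $\mathbb F[t]$-module on the generators in the $\mathrm{Spin}^c$ structure of $\xi_0$. Its differential counts index-one discs with $n_z=0$, weighted by $t^{n_w}$. By (F4), $\mathbf x$ is a cycle.

Since $L^*$ generates $H_1(Y_0)$, the periodic domains with $n_z=0$ are generated by a domain $\Pi$ with $n_w(\Pi)=1$. Its Maslov index is the evaluation of the Chern class, namely $\delta=\pm(2g-2)\neq0$. Each generator $\mathbf y$ is joined to $\mathbf x$ by a unique domain $D_{\mathbf y}$ with $n_z=n_w=0$. Set
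$$\deg\mathbf y=\mu(D_{\mathbf y}),\qquad\deg t=-\delta.$$
A domain from $\mathbf y$ to $\mathbf y'$ with $n_z=0$ and $n_w=j$ equals $D_{\mathbf y}-D_{\mathbf y'}+j\Pi$. Hence the differential has degree $-1$.

At $t=0$ we obtain the sutured summand of Step 3. Its homology has dimension at most $2r$, and $[\mathbf x]\neq0$ by Step 2. At $t=1$ we obtain $\widehat{CF}(-Y_0,\mathfrak s_{\xi_0};\mathbb F)$, whose homology has dimension $2r$ by Lemma 5(2). Lemma 6 shows that $c(\xi_0)$ survives. The other coherent orientation system on $Y_0$ corresponds to $t=-1$, so the conclusion holds for both systems. ∎

## 6. Wu's argument and the proof of Theorem A

Non-vanishing of $c$ does not formally imply non-vanishing of $c^+$, which (F3) requires. A connected sum repairs this.

Let $\zeta_\pm$ be the Legendrian surgeries on the two stabilizations of the right-handed trefoil with $tb=1$ in the standard $S^3$. They are contact structures on $Y_*=\Sigma(2,3,7)$.

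**Lemma 8.** *If $c(\xi)$ survives in $\mathbb F$, then $c^+(\xi\#\zeta_+)$ survives in $\mathbb F$.*

*Proof.* Work over $\mathbb F$. We first show that $c^+(\zeta_+)\notin\operatorname{im}U$. By [OS2], $HF^+(-Y_*)=\mathcal T^+\oplus\mathbb F$, where the bottom of the tower and the second summand lie in degree zero. Thus $\operatorname{im}U=\mathcal T^+$.

The two stabilizations have rotation numbers $\pm1$, so they give distinct $\mathrm{Spin}^c$ structures $\mathfrak t_\pm$ on the surgery cobordism. This cobordism is negative definite. So $F_{\mathfrak t_-}$ is an isomorphism on $HF^\infty$, and it has degree zero [OS2]. Hence $F^+_{\mathfrak t_-}$ is injective on $\mathcal T^+$. By (F3), $c^+(\zeta_+)$ is killed by $F^+_{\mathfrak t_-}$ but not by $F^+_{\mathfrak t_+}$. It therefore lies outside $\mathcal T^+$.

Let $\beta$ be the composite $\widehat{HF}\to HF^+\to\widehat{HF}$ of the canonical map and the connecting map for multiplication by $U$. We have just shown that $\beta c(\zeta_+)\neq0$.

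Write the differential on $CF^-$ as $\partial_0+U\partial_1+\cdots$. Then $\beta$ is induced by $\partial_1$. The Künneth equivalence [OS1, Theorem 6.2] identifies $CF^-$ of a connected sum with the tensor product over $\mathbb F[U]$. Modulo $U$, its triangle counts split over the two summands. They give the usual Künneth isomorphism for $\widehat{HF}$, under which contact classes multiply. Therefore
$$\beta c(\xi\#\zeta_+)=\beta c(\xi)\otimes c(\zeta_+)\ \pm\ c(\xi)\otimes\beta c(\zeta_+).$$
The classes $c(\zeta_+)$ and $\beta c(\zeta_+)$ are nonzero and have different degrees, and $c(\xi)\neq0$. So the right side is nonzero. Since $\beta$ factors through $HF^+$, we get $c^+(\xi\#\zeta_+)\neq0$. ∎

**Proof of Theorem A.** Take $(M,\eta)$ from Corollary 3 and $(Y_0,\xi_0)$ from Proposition 7. Form $(Z,\xi_Z)=(Y_0,\xi_0)\#(Y_*,\zeta_+)$, taking the sum away from $M$. By Lemma 8, $c^+(\xi_Z)$ survives in every characteristic in $\mathcal S$.

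**The manifold.** Choose right-handed Legendrian trefoils $\Lambda_1,\dots,\Lambda_k$ with $tb=1$, in disjoint Darboux balls away from $M$ and the surgery torus. For $\varepsilon\in\{\pm1\}^k$, stabilize $\Lambda_i$ once with sign $\varepsilon_i$, inside a fixed tubular neighbourhood $\nu_i$. Legendrian surgery on these knots gives a smooth manifold $Z'$ that is independent of $\varepsilon$, with $H_1(Z')=\mathbb Z$.

By Myers [My], a generator of $H_1(Z')$ is represented by a hyperbolic knot $\Lambda_0$. Since $M$ is a handlebody, we can isotope $\Lambda_0$ off $M$ and all the surgered solid tori. After sliding it over the $(-1)$-framed trefoils, we may assume that it has linking number zero with each of them.

Make $\Lambda_0$ Legendrian in the complement of these sets, where the contact structure does not depend on $\varepsilon$. By Thurston's Dehn surgery theorem, after enough stabilizations, Legendrian surgery on $\Lambda_0\subset Z'$ gives a hyperbolic manifold $Y$. It is a homology sphere, being integral surgery on a generator of $H_1(Z')=\mathbb Z$. We obtain $2^k$ contact structures $\xi_\varepsilon$ on $Y$, each containing $(M,\eta)$.

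**Independence.** Let $W$ be the common cobordism from $Z$ to $Y$, with canonical $\mathrm{Spin}^c$ structures $\mathfrak t_\varepsilon$. The class $c_1(\mathfrak t_\varepsilon)$ evaluates to $\varepsilon_i$ on the capped Seifert surface of the $i$-th trefoil. So the $\mathfrak t_\varepsilon$ are distinct, and (F3) gives
$$F^+_{W,\mathfrak t_\varepsilon}\bigl(c^+(\xi_{\varepsilon'})\bigr)=\begin{cases}\pm c^+(\xi_Z)&\text{if }\varepsilon=\varepsilon',\\0&\text{otherwise.}\end{cases}$$
If $\operatorname{char}\mathbb F\in\mathcal S$, the classes $c^+(\xi_\varepsilon)$ are therefore linearly independent in $HF^+(-Y)\otimes\mathbb F$. So are their preimages $c(\xi_\varepsilon)$. This proves (1).

**Vanishing and torsion.** By (F2a), each $c(\xi_\varepsilon)$ and each $c^+(\xi_\varepsilon)$ is a homomorphic image of $EH(\eta)$. This proves (2).

If $\mathcal S=\{p\}$, it also shows that these classes are killed by $p$. They thus define a homomorphism from $(\mathbb Z/p)^{2^k}$ to $\widehat{HF}(-Y)$, and another to $HF^+(-Y)$. Linear independence modulo $p$ gives each homomorphism a left inverse. This proves (3).

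**Homotopy classes.** View $\xi_\varepsilon$ as Legendrian surgery on $L$, $\Lambda_0$ and the stabilized trefoils in the contact homology sphere $S^3\#Y_*$. The intersection form of the cobordism is the sum of a fixed unimodular $2\times2$ block and $k$ copies of $\langle-1\rangle$. The Chern class is independent of $\varepsilon$ on the first block, and takes the values $\varepsilon_i$ on the others. So its square does not depend on $\varepsilon$, and neither does $d_3(\xi_\varepsilon)$. On a homology sphere, $d_3$ determines the homotopy class of a plane field [Go]. ∎

## References

[EH] J. Etnyre, K. Honda, *Knots and contact geometry I*, J. Symplectic Geom. 1 (2001).

[EV] J. Etnyre, D. S. Vela-Vick, *Torsion and open book decompositions*, Int. Math. Res. Not. (2010).

[Gh] P. Ghiggini, *Ozsváth–Szabó invariants and fillability of contact structures*, Math. Z. 253 (2006).

[GHV] P. Ghiggini, K. Honda, J. Van Horn-Morris, *The vanishing of the contact invariant in the presence of torsion*, arXiv:0706.1602.

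[Go] R. Gompf, *Handlebody construction of Stein surfaces*, Ann. of Math. 148 (1998).

[HKM1] K. Honda, W. Kazez, G. Matić, *The contact invariant in sutured Floer homology*, Invent. Math. 176 (2009).

[HKM2] K. Honda, W. Kazez, G. Matić, *Contact structures, sutured Floer homology and TQFT*, arXiv:0807.2431.

[JM] S. Jabuka, T. Mark, *On the Heegaard Floer homology of a surface times a circle*, Adv. Math. 218 (2008).

[J1] A. Juhász, *Holomorphic discs and sutured manifolds*, Algebr. Geom. Topol. 6 (2006).

[J2] A. Juhász, *Floer homology and surface decompositions*, Geom. Topol. 12 (2008).

[J3] A. Juhász, *The sutured Floer homology polytope*, Geom. Topol. 14 (2010).

[LOSS] P. Lisca, P. Ozsváth, A. Stipsicz, Z. Szabó, *Heegaard Floer invariants of Legendrian knots in contact three-manifolds*, J. Eur. Math. Soc. 11 (2009).

[Ma] P. Massot, *Infinitely many universally tight torsion free contact structures with vanishing Ozsváth–Szabó contact invariants*, Math. Ann. 353 (2012).

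[My] R. Myers, *Excellent 1-manifolds in compact 3-manifolds*, Topology Appl. 49 (1993).

[OS1] P. Ozsváth, Z. Szabó, *Holomorphic disks and three-manifold invariants: properties and applications*, Ann. of Math. 159 (2004).

[OS2] P. Ozsváth, Z. Szabó, *Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary*, Adv. Math. 173 (2003).

[OS3] P. Ozsváth, Z. Szabó, *Holomorphic disks and knot invariants*, Adv. Math. 186 (2004).

[OS4] P. Ozsváth, Z. Szabó, *Heegaard Floer homology and contact structures*, Duke Math. J. 129 (2005).

[OS5] P. Ozsváth, Z. Szabó, *Knot Floer homology and integer surgeries*, Algebr. Geom. Topol. 8 (2008).

[OSS] P. Ozsváth, A. Stipsicz, Z. Szabó, *Grid Homology for Knots and Links*, AMS, 2015.

[Pl] O. Plamenevskaya, *Contact structures with distinct Heegaard Floer invariants*, Math. Res. Lett. 11 (2004).

[Ra] J. Rasmussen, *Floer homology and knot complements*, Ph.D. thesis, Harvard University, 2003.

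[SV] A. Stipsicz, V. Vértesi, *On invariants for Legendrian knots*, Pacific J. Math. 239 (2009).

[Wu] H. Wu, *On Legendrian surgeries*, Math. Res. Lett. 14 (2007).
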